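# The limit shape of first-passage percolation is differentiable in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the time constant of i.i.d. first-passage percolation on $\mathbb Z^d$ is continuously differentiable away from the origin, for every $d\ge2$. The weights need a third moment and a doubling condition at the bottom of their support. Exponential and uniform weights are included. In the plane we need only a finite mean.

## 1. Background and result

Give the edges of $\mathbb Z^d$ i.i.d. weights $t_e\ge0$ with distribution function $F$, and let $a$ be the minimum of their support. Let $T(\gamma)$ be the total weight of a path $\gamma$, and let $T(x,x')$ be the infimum over paths from $x$ to $x'$. The time constant is $\mu(x)=\lim_n \mathbb E\,T(0,\lfloor nx\rfloor)/n$, and the limit shape is $\{\mu\le1\}$. Whether this shape has a differentiable boundary is a long-standing question [ADH].

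**Previous results.**

- Auffinger and Damron [AD] proved differentiability at the edges of the percolation cone in $d=2$.
- OpenAI [O] proved differentiability in $d=2$ for Gamma weights, and strict convexity for exponential weights.
- Janjigian, Rassoul-Agha and Seppäläinen [JRS] adapted [O] to planar *directed* last-passage percolation with general weights, under moment assumptions. They expect the same extension for planar first-passage percolation.

I know of no earlier non-degenerate law for which differentiability was proved in any dimension $d\ge3$.

**Theorem.** *Suppose that $t_e$ is not constant, $\mathbb Et_e<\infty$, and $F(0)<p_c(d)$, the bond percolation threshold. Assume one of the following.*

**(I)** *$d\ge2$ is arbitrary, $\mathbb Et_e^3<\infty$, and there are $\lambda,\Lambda>1$ and $x_0>0$ such that*
$$2F(a+x)\le F(a+\lambda x)\le\Lambda F(a+x)\qquad(0<x\le x_0).\tag{D}$$

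**(II)** *$d=2$.*

*Then $\mu$ is continuously differentiable on $\mathbb R^d\setminus\{0\}$.*

Condition (D) holds whenever $F(a+x)\asymp x^\alpha$ as $x\downarrow0$ for some $\alpha>0$. Thus (I) covers exponential weights (the Eden model) and all Gamma, uniform, Beta and Weibull laws. It allows atoms and gaps away from $a$, but it forces $F(a)=0$. Case (II) also allows an atom at $a$. Strict convexity is not addressed here.

Every supporting hyperplane of the limit shape contains an extreme point, and by the theorem no point lies on two of them. So for these laws the shape has uncountably many extreme points and **is not a polytope**. In particular, the planar coalescence and midpoint estimates of [DEP], which assume more than 32 or 40 extreme points, hold for every absolutely continuous law with an exponential moment.

**Method and credit.** Dunlap and Ryzhik [DR] study the shock between two stationary solutions of the stochastic Burgers equation, with heights $H_{\rm T}$ and $H_{\rm B}$. Their key idea is to use $\zeta=(H_{\rm T}-H_{\rm B})/2$ as the transverse coordinate. After the average height is subtracted, the shock becomes the deterministic profile $-\log(2\cosh\zeta)$.

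A corner of the limit shape supplies such a top and bottom pair, and the zero-temperature profile is $|\zeta|$. Section 3 shows that this profile bounds passage times in a slab from below. The proof then has three further steps.

1. Violations of this bound are quantitatively rare (Section 4). Otherwise we could insert them into a long path at times of our choosing.
2. The lower tail of a passage time cannot end abruptly (Section 5). Hence typically costly displacements are very rarely cheap.
3. Geodesics nevertheless make such displacements cheaply. This forces the sets of typically cheap displacements to grow at an impossible rate (Sections 6 and 7).

The overall frame also appears in the planar proof [O]: two extreme supporting functionals, a qualitative estimate in strips like Lemma 4, and a final van den Berg–Kesten count. When $d\ge3$, a path in a slab has unboundedly many transverse positions, and no curvature estimate is available to control them. Steps 1 and 2 and the sumset argument in step 3 are the new ingredients that overcome this. Cutting a geodesic according to a set of cheap increments is an idea of Alexander [A].

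## 2. Preliminaries

Write $|\cdot|$ for the $\ell^1$ norm. We use three known results.

**(A)** [K] If $\mathbb Et_e<\infty$ and $F(0)<p_c$, then $\mu$ is a norm with the symmetries of the lattice. Also $\mathbb ET(0,z)\ge\mu(z)$, and $T(0,\lfloor nx\rfloor)/n\to\mu(x)$ in $L^1$.

**(B)** [DK, Theorem 2.1] If $F(0)<p_c$ and the minimum of $d$ independent weights has a second moment, then $\mathbb P(T(0,z)\le\mathbb ET(0,z)-s\sqrt{|z|})\le e^{-cs^2}$ for $s\ge0$ and $z\ne0$. A finite mean implies this moment condition. Hence
$$\mathbb P\big(T(0,z)\le\mu(z)-\varepsilon|z|\big)\le e^{-c\varepsilon^2|z|}.\tag{1}$$
In particular, almost surely only finitely many self-avoiding paths from a given point have weight below a given bound. So the finite infima over paths below are attained.

**(C)** (Plünnecke–Ruzsa; see [TV, Chapter 6].) If $A,B\subset\mathbb Z^d$ are finite and nonempty and $\#(A+B)\le\Gamma\,\#B$, then $\#(nA-nA)\le\Gamma^{2n}\#B$. Here $nA$ is the $n$-fold sumset.

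### Coordinates at a corner

A differentiable convex function is $C^1$. So suppose, for a contradiction, that $\mu$ is not differentiable at some $\xi\ne0$. Then two distinct linear functionals are at most $\mu$ everywhere and equal to $\mu$ at $\xi$. On the line through them, the functionals that are at most $\mu$ form a segment $[\ell_-,\ell_+]$. Put
$$\ell=\tfrac12(\ell_++\ell_-),\qquad y=\tfrac12(\ell_+-\ell_-)\ne0 .$$
Then $\mu\ge\ell+|y|$, $\ell(\xi)=\mu(\xi)$ and $y(\xi)=0$. Every statement below also holds with $\ell_+$ and $\ell_-$ interchanged. Constants $c,C$ depend only on $d$, $F$, $\xi$ and $\ell_\pm$, unless other dependence is indicated.

By symmetry, assume that $\ell(e_i)\ge0$ for all $i$ and that $1\in I:=\{i:\ell(e_i)>0\}$. Define the *level* of a point by $h(z)=\sum_{i\in I}z_i$.

Reflection symmetry gives $(\mu-\ell)(z)\ge2\sum_{i\in I}\ell(e_i)z_i^-$. Also $\ell(z)\le \max_i\ell(e_i)\,\big(h(z)+\sum_{i\in I}z_i^-\big)$. Combining these with $\mu\ge c|\cdot|$, we get
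$$(\mu-\ell)(z)\ge c_0\big(|z|-C_0h(z)\big).\tag{2}$$
Thus $h(\xi)>0$, and $h$ and $y$ are linearly independent.

### Bridges and cheap displacements

For a path $\gamma$ from $x$ to $x'$, its *excess* is $R(\gamma)=T(\gamma)-\ell(x'-x)$. Its *gain* is $\ell_+(x'-x)-T(\gamma)$, and its *loss* is minus its gain. Its *width* is $\max_{u\in\gamma}|y(u-x)|$.

The level of an edge is the smaller of the levels of its endpoints. We call $\gamma$ a *bridge* if all its edges have levels in $[h(x),h(x'))$. The empty path is a bridge. Let $R_w(x,x')$ be the least excess of a bridge from $x$ to $x'$ of width at most $w$, or $+\infty$ if there is none. Set
$$G_w(x,z)=y(z)-R_w(x,x+z),$$
$$Q_w=\{z:\mathbb P(R_w(0,z)\le w)\ge\tfrac12\},\qquad\tau(w)=\sup_{z\in Q_w}|z|.$$
The sets $Q_w$ contain $0$, increase with $w$, and lie in $\{|y|\le w,\ h\ge0\}$.

If $h(u)\ge1$, there is a deterministic *short bridge* from $0$ to $u$ with $|u|$ edges. First take the steps that preserve $h$. Then alternate upward and downward steps until the downward ones are used up, and finish upward. By Markov's inequality, for large $w$,
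$$\{h\ge1,\ |u|\le cw\}\subset Q_w,\qquad\{|u|\le cw\}\subset Q_w-Q_w,\qquad\tau(w)\ge cw.\tag{3}$$

**Lemma 1.** *For large $w$, $\;Q_w+Q_w+2e_1\subset Q_{C_1w}$.*

*Proof.* Let $z\in Q_w+Q_w$. Consecutive bridges use disjoint levels, so $\mathbb P(R_{2w}(0,z)\le2w)\ge1/4$. Choose lattice points $u_1,u_2,u_3$ of level $1$ and norm at most $Cw$ whose $y$-values are more than $4w$ apart. The events $\{R_{2w}(u_i,u_i+z)\le2w\}$ are independent, so one of them occurs with probability at least $37/64$. With probability at least $59/64$, the six short bridges $0\to u_i$ and $u_i+z\to z+2e_1$ all have excess at most $Cw$. Concatenate. ∎

The next comparison is a version of McDiarmid's argument [M].

**Lemma 2.** *Let $(f_\alpha)$ be finitely many coordinatewise nondecreasing functions of finitely many variables. Let $(X_j)$ be independent. Let the families $(X_{j,\alpha})_\alpha$ be independent over $j$, with each $X_{j,\alpha}$ distributed as $X_j$. Then $\max_\alpha f_\alpha((X_{j,\alpha})_j)$ stochastically dominates $\max_\alpha f_\alpha((X_j)_j)$.*

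*Proof.* Replace one family at a time by a single variable. Given the other variables, the sets $\{x_j:f_\alpha>b\}$ are nested half-lines. The probability that some $X_{j,\alpha}$ lies in its half-line is at least the probability that $X_j$ lies in the largest one. ∎

Let $\alpha$ range over tuples of edge-disjoint self-avoiding paths, and give each member of the tuple its own independent environment. Passing to the limit from finite families gives the *BK inequality*: the probability of finding edge-disjoint paths that satisfy prescribed upper bounds on their weights is at most the corresponding probability in independent environments.

**Lemma 3 (ramps).** *Fix $\varepsilon>0$. For all large $w$ there are $v\in\mathbb Z^d$ with*
$$10w\le y(v)\le11w,\qquad w/C_\varepsilon\le h(v)\le C_\varepsilon w,$$
*and a finite family of bridges from $0$ to $v$ inside $\{-w\le y\le12w\}$ whose best member satisfies $\mathbb E(\mathrm{loss})_+\le\varepsilon w$.*

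We call the best member of any translate of this family a *ramp*.

*Proof.* Let $\varepsilon'=\varepsilon/12$. Since $\ell_+$ is an endpoint of the segment, some $u$ satisfies $\mu(u)<\ell_+(u)+\varepsilon'y(u)$. This forces $y(u)>0$. Adding a large multiple of $\xi$ preserves the inequality and makes $h(u)>0$.

By continuity, homogeneity and (A), we may take $u\in\mathbb Z^d$ and $r<\infty$ with $\mathbb ET'(0,u)<\ell_+(u)+\varepsilon'y(u)$, where $T'$ uses only paths in the ball of radius $r$. Concatenate $\lceil10.5w/y(u)\rceil$ translates of this family of paths, and add $r+1$ steps $e_1$ at each end. The translated passage times are identically distributed and finitely dependent. The $L^1$ law of large numbers gives $\mathbb E(\mathrm{loss})_+\le11\varepsilon'w+o(w)$. ∎

## 3. The shock inequality in a slab

For $\eta\in(0,1)$ define top and bottom stationary subsolutions
$$\Phi_\pm(x)=\sup_z\big[(1-\eta)\ell_\pm(z)-T(x,z)\big].$$
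The fields $\Phi_\pm-(1-\eta)\ell_\pm$ are stationary and nonnegative, and they are integrable by (1). The triangle inequality gives $\Phi_\pm(x')-\Phi_\pm(x)\le T(x,x')$. In the variables $\bar\Phi=(\Phi_++\Phi_-)/2$ and $\zeta=(\Phi_+-\Phi_-)/2$ of [DR], this reads
$$T(x,x')-\big(\bar\Phi(x')-\bar\Phi(x)\big)\ge|\zeta(x')-\zeta(x)|.\tag{4}$$
In a slab of width $w$ we may replace $\bar\Phi$ and $\zeta$ by $\ell$ and $y$, with an error $o(w)$ that does not depend on the length of the path.

**Lemma 4.** *As $w\to\infty$, $\;\sup_z\mathbb E\,G_w(0,z)_+=o(w)$.*

*Proof.* We may assume $|y(z)|\le w$. Fix $\varepsilon$ and take $v$ from Lemma 3. Put $x_0=0$ and
$$x_{i+1}=x_i+z\,\mathbf 1\{G_w(x_i,z)>0\}+v.$$
That is, we use the best bridge if it gains, and then we climb a ramp.

The values $x_0,\dots,x_i$ are determined by edges in $\{y\le y(x_i)-8w\}$. The next bridge and the two possible next ramps lie in $\{y\ge y(x_i)-2w\}$. So, given $x_0,\dots,x_i$, they have their unconditional laws. Therefore
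$$\mathbb E[\ell_+(x_n)-T(0,x_n)]\ge n\big(\mathbb EG_w(0,z)_+-2\varepsilon w\big).$$
By (4), $T(0,x_n)\ge(1-\eta)\ell_+(x_n)-\Phi_+(0)$. So the left side is at most $\mathbb E\Phi_+(0)+C\eta n(|z|+|v|)$. Divide by $n$, let $n\to\infty$, and then let $\eta\to0$. ∎

## 4. Inserting rare gains into a long path

Call a level $s$ *$r$-good* for a path if the part of the path between its first and last visits to $\{h=s\}$ has diameter at most $r$.

**Lemma 5.** *For every $\eta>0$ there are $r,\varepsilon>0$ such that the following holds with probability tending to $1$ as $n\to\infty$. For every self-avoiding path from $0$ to $\{h=n\}$ with excess at most $\varepsilon n$, all but at most $\eta n$ of the levels $1,\dots,n$ are $r$-good.*

*Proof.* We use skeletons as in [K]. Fix a small $\varepsilon\le c_0/2$. Apply (1) with $\varepsilon/2$, and choose first $\theta>0$ small and then an integer $\rho$ large, so that
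$$\sum_{|u|=\rho}\mathbb Ee^{\theta(\mu(u)-\varepsilon\rho-T(0,u))}\le\tfrac12.$$
For a sequence $\mathbf u=(u_0,\dots,u_{m-1})$ with $|u_i|=\rho$, let $T(\mathbf u)$ be the least weight of a self-avoiding path from $0$ through the partial sums in order. By the BK inequality,
$$\mathbb E\sum_{\mathbf u}\exp\Big(\theta\Big[\sum_i(\mu(u_i)-\varepsilon\rho)-T(\mathbf u)\Big]\Big)\le2 .$$
So, with probability tending to $1$, every square bracket is at most $\varepsilon n$.

Take a path as in the statement. Cut it each time it reaches distance $\rho$ from the previous cut point. This gives complete steps $u_0,\dots,u_{m-1}$ and a last incomplete step, numbered $m$. Put $f_i=(\mu-\ell)(u_i)\ge0$. For large $n$ we get $\sum(f_i-\varepsilon\rho)\le3\varepsilon n$. Summing (2) then gives $m\rho\le Cn$, and hence $\sum f_i\le C\varepsilon n$.

Call $i$ bad if $f_i+\dots+f_{j-1}>c_0\rho(j-i)/2$ for some $j\in(i,m]$. Covering the bad indices greedily by disjoint such intervals shows that there are at most $C\varepsilon n/\rho$ of them. The bad steps therefore meet at most $C\varepsilon n$ levels.

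For any other level, let the first and last visits lie in steps $i\le j$. Then $h(u_i+\dots+u_{j-1})\le2\rho$. Since $i$ is not bad, (2) gives $j-i\le4C_0$. So this level is $r$-good with $r=(4C_0+2)\rho$. Choose $\varepsilon$ with $C\varepsilon\le\eta$. ∎

**Proposition 6.** *For each $k\ge1$ there is a constant $A_k$ with the following property. Let $G_{j,i}$ be independent copies of $G_w(0,z)$. Then, as $w\to\infty$,*
$$\mathbb E\Big(\sum_{j=1}^k\max_{i\le M}G_{j,i}-4w\Big)_+=o(w),$$
*uniformly over $z$ with $h(z)\ge1$ and integers $M\ge1$ with $A_kM(h(z)+w)\le\tau(w)$.*

*Proof.* We may assume $|y(z)|\le w$. Take $r$ from Lemma 5 with $\eta=1/(12k)$, and $v$ from Lemma 3 with $\varepsilon=1/(8k)$. Put $\Delta=2v+z+e_1$ and $L=h(\Delta)$. For large $w$ we have $L>r$ and $18w\le y(\Delta)\le24w$.

*Step 1: a reference path and candidate levels.* Choose $z_0\in Q_w$ with $|z_0|\ge A_kM(h(z)+w)$, and let $n=h(z_0)$. By (1), we have $w\ge(\mu-\ell)(z_0)-c_0|z_0|/4$. If $A_k$ is large, (2) then gives $n\ge c|z_0|$. Enlarging $A_k$, we ensure that $kML<n/2$ and that Lemma 5 applies to paths of excess at most $w$.

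For an integer offset $1\le s_*\le n/2$, define
$$s_{j,i}=s_*+((j-1)M+i)L\qquad(1\le j\le k,\ 1\le i\le M).$$
For $\mathbf i\in\{1,\dots,M\}^k$ write $s_j=s_{j,i_j}$, and put $s_0=0$ and $s_{k+1}=n$. Let $E_{\mathbf i}$ be the event that some self-avoiding bridge from $0$ to $z_0$, of width and excess at most $w$, has $s_1,\dots,s_k$ all $r$-good.

With probability at least $1/3$, there is such a bridge with at most $\eta n$ levels that are not $r$-good. For uniform $s_*$, each $s_j$ is one of these levels with probability at most $3\eta$. We can therefore fix $s_*$ so that the average of $\mathbb P(E_{\mathbf i})$ over $\mathbf i$ is at least $1/4$.

*Step 2: scaffolds.* Choose points $x_j,x_j'$ of level $s_j$ with $|x_j-x_j'|\le r$, for $1\le j\le k$. Set $x_0'=0$ and $x_{k+1}=z_0$. Choose bridges $\gamma_j\subset\{|y|\le w\}$ from $x_j'$ to $x_{j+1}$, for $0\le j\le k$. Put $p_j=x_j+(j-1)\Delta$. The resulting *scaffold for $\mathbf i$* consists of:

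- the translated bridges $\gamma_j+j\Delta$;
- the ramps starting at $p_j$ and at $p_j+v+z$;
- the short bridges from $p_j+2v+z$ to $x_j'+j\Delta$.

It has $k$ gaps, from $p_j+v$ to $p_j+v+z$. Filling them with bridges of width at most $w$ gives a bridge from $0$ to $z_0+k\Delta$ of width at most $30kw$.

Call $\mathbf i$ *viable* if it has a scaffold of total gain at least $-4w$. We claim that
$$\mathbb P(\mathbf i\text{ is viable})\ge\tfrac12\mathbb P(E_{\mathbf i}).\tag{5}$$
Consider the windows of levels $W_{j,i}=s_{j,i}+(j-1)L+[0,L)$, which are pairwise disjoint. For fixed $\mathbf i$, give each edge $e$ with level in $[s_j,s_{j+1})$ the auxiliary weight $t_{e+j\Delta}$. These weights are i.i.d., and they are independent of the original weights in the windows $W_{j,i_j}$.

If $E_{\mathbf i}$ occurs for the auxiliary weights, cut a witnessing bridge at its first and last visits to each $s_j$. Discard the portions between these visits, which are disjoint because $L>r$. The translated remaining pieces have total gain at least $-2w-Ckr\ge-3w$.

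The ramps and short bridges lie in the windows $W_{j,i_j}$. So the positive parts of their losses have total conditional mean at most $w/4+Ck(r+1)\le w/2$. Markov's inequality proves (5).

*Step 3: filling the gaps.* Let the *zone* $Z_{j,i}$ be the set of edges with level in $s_{j,i}+(j-1)L+h(v)+[0,h(z))$ and both endpoints in
$$\{8w\le y-(j-1)y(\Delta)\le13w\}.$$
The zones are disjoint. No scaffold, for any $\mathbf i$, depends on an edge of a zone. Indeed, the bridges $\gamma_j+j\Delta$ avoid the zones because of their $y$-values, and the ramps and short bridges avoid them because of their levels.

Condition on all weights outside the zones. For each viable $\mathbf i$, fix a scaffold of gain at least $-4w$. The best gain $G_w(p_j+v,z)$ in its $j$th gap depends only on $Z_{j,i_j}$ and has the law of $G_w(0,z)$. By Lemma 2, $G_{30kw}(0,z_0+k\Delta)$ stochastically dominates
$$\max_{\mathbf i\text{ viable}}\ \sum_jG_{j,i_j}-4w,$$
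where the $G_{j,i}$ are independent of the environment.

Let $i_j^*$ maximize $G_{j,i}$, with ties broken uniformly. Then $\mathbf i^*$ is uniform, and it is independent of the maximal values and of the environment. By (5) it is viable with probability at least $1/8$. So the expectation in the proposition is at most $8\,\mathbb EG_{30kw}(0,z_0+k\Delta)_+$. This is $o(w)$ by Lemma 4. ∎

**Corollary 7.** *Fix $K\ge1$ and $\delta>0$. For all large $w$ and all $z$, the variable $X=|y(z)|-R_w(0,z)-\delta w$ satisfies*
$$\mathbb P(X>0)+\frac{\mathbb EX_+}{w}\le\frac{|z|+w}{\tau(Kw)}.$$

*Proof.* We may assume $h(z)\ge1$ and, by symmetry, $y(z)\ge0$. Put $W=Kw$, $k=\lceil5K/\delta\rceil$, $A=\max(A_1,A_k)$ and $G=G_W(0,z)\ge X+\delta w$. If $\tau(W)<A(h(z)+W)$, then the right side is at least $1/(AK)$ and Lemma 4 suffices.

Otherwise take an integer $M\ge1$ with $AM(h(z)+W)\le\tau(W)$, and let $G^*$ be the maximum of $M$ independent copies of $G$. Proposition 6 gives $W\,\mathbb P(G^*>\delta w)^k=o(W)$. Hence $M\,\mathbb P(G>\delta w)=o(1)$. The case $k=1$ then gives
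$$o(W)=\mathbb E(G^*-4W)_+\ge M\,\mathbb P(G\le4W)^{M-1}\,\mathbb E(G-4W)_+\ge\tfrac M2\,\mathbb E(G-4W)_+ .$$
Since $X_+\le4W\mathbf 1\{G>\delta w\}+(G-4W)_+$, the left side in the corollary is $o(1)/M$. Take $M$ as large as allowed, or let $M\to\infty$ if $\tau(W)=\infty$. ∎

**Lemma 8.** *$\tau(w)$ is finite, and $\log\tau(w)=o(w)$.*

*Proof.* We first show that $\ell(e_i)+|y(e_i)|>a$ for some $i\in I$. If not, then $\mu(\xi)=\ell(\xi)\le a|\xi|\le\mu(\xi)$.

In case (I) this is impossible. We have $F(a)=0$, so the weights $t_e-a$ have a positive time constant by (A), and $\mu(\xi)>a|\xi|$.

In case (II), equality forces $\ell(e_i)=a>0$ and $y(e_i)=0$ whenever $\xi_i\ne0$. Since $y\ne0$, the vector $\xi$ lies on an axis, and $\mu(e_1)=a$. However, a self-avoiding path from $0$ to $ne_1$ of weight at most $a(1+\varepsilon)n$ has at most $\varepsilon n$ steps other than $e_1$. The number of such step sequences grows at an exponential rate that vanishes as $\varepsilon\to0$. Each has so small a weight with probability at most $e^{-cn}$, because $\mathbb Et_e>a$. Thus $\mu(e_1)>a$, a contradiction.

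Now take the straight path from $0$ to $z=\lfloor cw\rfloor e_i$. With probability at least $e^{-Cw}$ all its weights are close enough to $a$ that $|y(z)|-R_w(0,z)>c'w$. Corollary 7 gives $\tau(Kw)\le2we^{Cw}$ for large $w$, with $C$ independent of $K$. Since $K$ is arbitrary, the lemma follows. ∎

## 5. The lower tail cannot end abruptly

In this section we assume (I). For concave functions of Gaussian variables, a statement like Proposition 10 follows from Ehrhard's inequality. We use instead a sequential coupling in the style of Marton and Talagrand [T]. Let $\phi$ be the quantile function of $F$.

**Lemma 9.** *There is $\theta_0\in(0,1]$ with the following property. Let $\rho>0$ and $\psi$ be functions on $[a,\infty)$ such that*
$$\mathbb E\rho(t_e)=1,\qquad0\le\psi\le\theta_0\rho,\qquad\rho(s')\ge\rho(s)-\psi(s)(s'-s)\quad\text{for all }s,s'.$$
*Let $U$ have density $\rho\circ\phi$ on $(0,1)$ and distribution function $S$. Put $t'=\phi(U)$ and $t=\phi(S(U))$. Then $t$ has law $F$, $t\ge t'$, $\rho\le2$, and*
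$$\mathbb E\Big[(t-t')\frac{\psi(t')}{\rho(t')}\Big]\le C\,\mathbb E\log\rho(t').\tag{6}$$

*Proof.* Translate so that $a=0$. Both $\rho$ and $\psi$ are nonincreasing, and $\rho'=-\psi$ almost everywhere. Hence $\rho(s)\ge\rho(0)e^{-\theta_0s}$. For small $\theta_0$ this gives $\rho\le2$ everywhere and $\rho\ge1/2$ on $[0,x_0]$. Also $u\le S(u)\le2u$, and $S(U)$ is uniform. Only (6) remains.

Let $\sigma^2=\operatorname{Var}\rho(t)$. Since $x\log x-x+1\ge(x-1)^2/4$ on $[0,2]$, we have $\mathbb E\log\rho(t')\ge\sigma^2/4$. Put
$$H(x)=\mathbb P(t'\le x<t)=\mathbb E[\rho(t)-1;\,t\le x]=\mathbb E[1-\rho(t);\,t>x].$$
By Fubini's theorem, $\sigma^2=\int_0^\infty H\psi$, and the left side of (6) equals
$$\int_0^\infty\mathbb E\big[(\psi/\rho)(t');\ t'\le x<t\big]\,dx.\tag{7}$$
On the event $t'\le x<t$ we have $U>F(x)/2$. By (D), this implies $t'>\min(x,x_0)/\lambda$.

*The range $x\le x_0$.* The ratio $H/F$ is nonincreasing, so (D) gives $H(x)\le\Lambda H(x/\lambda)$. The integrand in (7) is therefore at most $2\Lambda(H\psi)(x/\lambda)$. This range contributes at most $C\sigma^2$.

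*The range $x>x_0$.* Let $x_1=x_0/\lambda$. Since $0<F(x_1)\le1/2$ and $\rho$ is monotone, $|\rho(x_1)-1|\le C\sigma$. On $[0,x_1]$ the slope of $\rho$ is at most $-\psi(x_1)$, and the law of $t$ restricted to this interval is not a point mass. Hence $\psi(x_1)\le C\sigma$.

It follows that $1-\rho(s)\le C\sigma(1+s)$ for $s\ge x_1$. In particular $H(x)\le C\sigma\,\mathbb E[1+t;\,t>x]$.

We also have $(\psi/\rho)(s)\le C\sigma(1+x)$ for $x_1\le s\le x$. If $\rho(s)\ge1/2$, this follows from $\psi(s)\le\psi(x_1)$. Otherwise it follows from $(\psi/\rho)(s)\le1\le2(1-\rho(s))$. So this range contributes at most $C\sigma^2\,\mathbb E(1+t)^3$. ∎

**Proposition 10.** *There is $\kappa\in(0,1/4]$ with the following property. Let $Z$ be a constant plus the infimum of $T(\gamma)$ over a deterministic family of self-avoiding paths. Suppose that $e^{-\theta_0w}\le q<1$ and*
$$\mathbb P(Z\ge w)\ge\tfrac12,\qquad\mathbb P(Z<0)+\mathbb EZ_-/w\le q.$$
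*Then $\mathbb P(Z\le\kappa w)\le40q^\kappa$.*

*Proof.* Put $\theta=w^{-1}\log(1/q)\le\theta_0$. Define $g(x)=e^{-\theta x}$ for $x\ge0$ and $g(x)=1-\theta x$ for $x<0$. This function is convex and decreasing, and $|g'|\le\theta g$. By Markov's inequality, it suffices to prove
$$Y_0:=\mathbb Eg(Z)\le40q^{2\kappa}.$$
The hypotheses pass to subfamilies. By monotone convergence we may therefore assume that the family is finite and nonempty, with edges numbered $1,\dots,m$. We may also assume $Y_0\ge40\sqrt q$. Then
$$\mathbb E[g(Z);Z<0]\le(1+\theta w)q\le2\sqrt q\le Y_0/20,\tag{8}$$
and consequently $Y_0\le2$.

*The coupling.* Let $Y_i=\mathbb E[g(Z)\mid t_1,\dots,t_i]$, and let $\gamma^*$ be a measurably chosen minimizing path. Given $t_{<i}$, define
$$\rho_i(s)=\frac{\mathbb E[g(Z)\mid t_{<i},t_i=s]}{Y_{i-1}},\qquad\psi_i(s)=\frac{\mathbb E[\,|g'(Z)|\mathbf 1\{i\in\gamma^*\}\mid t_{<i},t_i=s]}{Y_{i-1}}.$$
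Changing $t_i$ from $s$ to $s'$ changes $Z$ by at most $(s'-s)\mathbf 1\{i\in\gamma^*\}$, as a signed inequality. Since $g$ is convex and decreasing, $\rho_i$ and $\psi_i$ satisfy the hypotheses of Lemma 9.

Apply that lemma successively, each time with $t'_{<i}$ as the past. We obtain weights $\mathbf t'$ with law $\mathbb P'=g(Z)\,\mathbb P/Y_0$, and weights $\mathbf t\ge\mathbf t'$ with law $\mathbb P$. Let $Z'$ and $Z$ be the corresponding values. Then
$$0\le Z-Z'\le\sum_i(t_i-t_i')\mathbf 1\{i\in\gamma^*(\mathbf t')\}.$$

Let $\nu$ be the first $i$ with $Y_i(\mathbf t')>2$, or $\infty$ if there is none. Multiply the last display by $(|g'|/g)(Z')\mathbf 1\{\nu=\infty\}$. In the $i$th term, bound this indicator by $\mathbf 1\{\nu\ge i\}$. Given the first $i$ steps of the coupling, the conditional mean of $(|g'|/g)(Z')\mathbf 1\{i\in\gamma^*(\mathbf t')\}$ is $(\psi_i/\rho_i)(t_i')$. So (6) gives
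$$\mathbb E\Big[(Z-Z')\frac{|g'|}{g}(Z');\ \nu=\infty\Big]\le C\sum_i\mathbb E'\Big[\log\frac{Y_i}{Y_{i-1}};\ \nu\ge i\Big]\le C\log\frac4{Y_0}.\tag{9}$$
The last step uses $Y_{\nu\wedge m}\le4$, which holds because $\rho_i\le2$.

*A lower bound for the left side of (9).* Regard $\nu$ as a stopping time under $\mathbb P$. Then $\mathbb E[g(Z);\nu<\infty]$ is at least $2\mathbb P(\nu<\infty)$, and by (8) it is at most $\mathbb P(\nu<\infty)+Y_0/20$. Hence $\mathbb P'(\nu<\infty)\le1/10$. Also $Z'<0$ has probability at most $1/20$, and $Z'>w/2$ has probability at most $\sqrt q/Y_0\le1/40$.

So, with probability at least $1/4$, we have $Z\ge w$, $0\le Z'\le w/2$ and $\nu=\infty$. The left side of (9) is therefore at least $\theta w/8$. This gives $Y_0\le4q^{c}$, as required. ∎

## 6. Cheap exits

Fix $\varepsilon>0$ so small that, for large $w$:

- $|u|\le\varepsilon w$ implies $|y(u)|\le w/8$;
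- $\{|u|\le2\varepsilon w\}\subset Q_w-Q_w$;
- $\tau(w)>\varepsilon w$.

Fix $\delta>0$ with $8\delta\le\min(c_0\varepsilon/2,\,1/8)$, and also $8\delta\le\kappa$ in case (I). Now fix an arbitrary $K\ge1$. From here on, how large $w$ must be may depend on $K$, but no constant does.

Let $\Omega\ni0$ be a set of lattice points in $\{|y|\le w/4\}$, of diameter $e^{o(w)}$. It will be chosen in Section 7. Let $\bar\Omega$ be $\Omega$ together with its neighbours, and put
$$B=Q_{\delta w},\qquad U=B+\bar\Omega,\qquad V=U+B-B,$$
$$N=\frac{2\,\#V}{\#B},\qquad q=\frac{\operatorname{diam}V+w}{\tau(Kw)}.$$
Then $U\subset\{|y|\le w/3\}$ and $N\ge2$. By Lemma 8, $\#V=e^{o(w)}$ and $q\ge e^{-o(w)}$.

Let $\mathcal C$ be the event that there are $x\in B$ and a self-avoiding path $\pi$ from $x$, with all vertices except possibly the last in $x+\Omega$, such that

- $R(\pi)\le-w$, or
- $\pi$ ends outside $x+\Omega$ and $R(\pi)<\delta w$.

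**Lemma 11.** *$\mathbb P(\mathcal C)\ge N^{-4/\delta}$.*

*Proof.* Fix $w$. By (A), a geodesic from $0$ to $\lfloor n\xi\rfloor$ has excess $o(n)$ in probability. Cut it into pieces: the piece starting at $x_i$ ends when it first leaves $x_i+\Omega$ or first has excess at most $-w$. There are $m\ge c_wn$ complete pieces, each of excess at least $-2w$. The remainder has excess at least $-w$.

Call a complete piece cheap if its excess is below $\delta w$. If fewer than $\delta m/4$ pieces are cheap, then the total excess is at least $\delta wm/4-w$, which is of order $n$. So, with probability tending to $1$, at least $\delta m/4$ pieces are cheap.

For a given $m$, consider sequences $(p_0,\dots,p_{m-1})$ with $p_0\in V$ and $p_{i+1}-p_i\in V$. Call a sequence successful if, for at least $\delta m/4$ indices $i$, the translates of $\mathcal C$ by $p_i$ have edge-disjoint witnesses. By the BK inequality, the expected number of successful sequences is at most $(2\,\#V)^m\,\mathbb P(\mathcal C)^{\delta m/4}$.

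A geodesic with $m$ pieces, of which at least $\delta m/4$ are cheap, produces $(\#B)^m$ successful sequences, namely all those with $p_i\in x_i-B$. By Markov's inequality, this event has probability at most $\big(N\,\mathbb P(\mathcal C)^{\delta/4}\big)^m$. If the base were less than $1$, the sum over $m\ge c_wn$ would tend to $0$, a contradiction. ∎

**Lemma 12.** *Suppose $q<1$. Outside an event of probability at most $N^2q+e^{-cw}$, the following holds. Every path $\pi$ in $U$, with displacement $z$, contains a bridge $\pi'$, with displacement $z'$, such that*
$$R(\pi)\ge R(\pi')+\tfrac{c_0}2|z-z'|-2\delta w,\qquad R(\pi')\ge|y(z')|-5\delta w.\tag{10}$$
*In case (I), outside a further event of probability at most $40N^2q^\kappa$, every bridge in $U$ with displacement outside $Q_w-B-B$ has excess at least $(\kappa-3\delta)w$.*

*Proof.* Outside an event of probability $e^{-cw}$, all $x,x'\in U$ with $h(x')\le h(x)$ satisfy
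$$T(x,x')-\ell(x'-x)\ge\tfrac{c_0}2|x'-x|-\delta w.\tag{11}$$
This is automatic when $|x'-x|\le cw$. For the other pairs it follows from (1), (2) and $\#U=e^{o(w)}$.

If $h(z)\le0$, take $\pi'$ empty. Otherwise let $\pi'$ run from the last visit of $\pi$ to its initial level until the next visit to its final level. Applying (11) to the rest of $\pi$ gives the first inequality in (10).

The remaining claims use a maximal inequality of Ottaviani type. Let $E(p,p',b)$ be the event that some bridge from $p+B$ to $p'-B$, of width at most $2w/3$, has excess less than $b$. We claim that
$$\mathbb P(E(p,p',b))\le4\,\mathbb P\big(R_w(p,p')<b+2\delta w\big).\tag{12}$$
Among the starting points of such bridges, choose $x$ of highest level, breaking ties by a fixed order. The event that $x$ is chosen depends only on edges of level at least $h(x)$. So it is independent of $\{R_{\delta w}(p,x)\le\delta w\}$, which has probability at least $1/2$.

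Hence, with probability at least $\mathbb P(E(p,p',b))/2$, some $x'\in p'-B$ has $R_{2w/3+\delta w}(p,x')<b+\delta w$. Choose such an $x'$ of lowest level, and extend to $p'$ in the same way. This proves (12).

Suppose a bridge in $U$ from $x$ to $x'$ has excess below $|y(x'-x)|-5\delta w$. Then $E(p,p',|y(p'-p)|-3\delta w)$ occurs for all $(\#B)^2$ pairs with $p\in x-B$ and $p'\in x'+B$. These points lie in $V$. For each pair in $V^2$, that event has probability at most $4q$, by (12) and Corollary 7. By Markov's inequality, such a bridge exists with probability at most $N^2q$.

In case (I), suppose also that $p'-p\notin Q_w$. By Corollary 7, Proposition 10 applies to $Z=R_w(p,p')+\delta w$. With (12), this gives $\mathbb P(E(p,p',(\kappa-3\delta)w))\le160q^\kappa$. If $x'-x\notin Q_w-B-B$, then all the $(\#B)^2$ pairs above have $p'-p\notin Q_w$. The same count proves the last claim. ∎

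When (10) holds, every path in $U$ has excess at least $-7\delta w$. By our choice of $\varepsilon$ and $\delta$, the excess is at least $\delta w$ if $|z-z'|>\varepsilon w$ or if $|y(z)|>w/4$. So any witness for $\mathcal C$ must then satisfy
$$R(\pi)<\delta w,\qquad z\notin\Omega,\qquad|y(z)|\le w/4,\qquad|z-z'|\le\varepsilon w.\tag{13}$$

## 7. Proof of the theorem

Put $\Sigma(w)=\tau(w)\,\#Q_w$. We show that there are constants $b\ge2$ and $C_*$ such that, for **every** $K\ge1$ and all $w\ge w_0(K)$,
$$\frac{\tau(Kw)}{\tau(bw)}\le\Big(\frac{2\,\Sigma(bw)}{\Sigma(w/b)}\Big)^{C_*}.\tag{14}$$

### Proof of (14) in case (I)

Take
$$\Omega=\{|y|\le w/4\}\cap\big(Q_w-B-B+\{|u|\le\varepsilon w\}\big).$$
Suppose $q<1$ and the conclusions of Lemma 12 hold. By (13), a witness for $\mathcal C$ has $z'\notin Q_w-B-B$. Then $R(\pi)\ge(\kappa-5\delta)w\ge\delta w$, so there is no witness. Lemma 11 now gives
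$$N^{-4/\delta}\le41N^2q^\kappa+e^{-cw}.$$
Since $2\le N=e^{o(w)}$, we conclude that $q\ge N^{-C}$. This bound is trivial if $q\ge1$.

We have $V\subset4Q_w-4Q_w$. So $\operatorname{diam}V+w\le C\tau(w)$, and (C) together with Lemma 1 gives
$$N\le2\Big(\frac{\#(Q_w+B)}{\#B}\Big)^8\le2\Big(\frac{\#Q_{C_1w}}{\#Q_{\delta w}}\Big)^8.$$
Substituting these bounds into $q\ge N^{-C}$ proves (14).

### Proof of (14) in case (II)

Now $(h,y)$ are coordinates on the plane, and each level contains of order $w$ lattice points with $|y|\le w$. Let $P_w(s)$ be the probability that some bridge in $\{|y|\le w\}$ from level $0$ to level $s\ge1$ has excess at most $w$. We need two facts, valid for large $w$.

*(i) If $P_w(s)\ge1/4$, then $Q_{C_2w}$ contains every $z$ with $h(z)=s+2$ and $|y(z)|\le w$.* Here we take $C_2\ge1$.

Use three disjoint translates of the crossing event between levels $1$ and $s+1$, as in Lemma 1. One occurs with probability at least $37/64$. The endpoints of a witnessing bridge are within $Cw$ of $0$ and $z$. The two short bridges that join them to $0$ and $z$ use other levels. So they have excess at most $Cw$ with conditional probability at least $9/10$, which proves (i).

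*(ii) $\#Q_{C_3w}\ge cw\,\tau(w)$.* Here we take $C_3\ge1$.

Take $z\in Q_w$ with $|z|=\tau(w)$, and let $n=h(z)$. Then $\tau(w)\le C(n+w)$. For $0<s<n$, cut a bridge to $z$ of width and excess at most $w$ at its first and last visits to level $s$. The middle part has excess at least $-Cw$. So one of the outer bridges has excess at most $Cw$, and $\max(P_{Cw}(s),P_{Cw}(n-s))\ge1/4$. Fact (i) now provides $cw(n-1)$ points of $Q_{C_3w}$, and (3) provides $cw^2$ points. This proves (ii).

Let $L=\tau(C_2w)$. By (i), $P_w(L)<1/4$. Put $\Gamma=L/\tau(\delta w/C_3)\ge1$ and $M=\lceil C'\Gamma\rceil$, with $C'$ to be chosen. Take
$$\Omega=\{|y|\le w/4,\ |h|\le(M+1)L\}.$$
Then $\operatorname{diam}V+w\le CML$ and $\#V\le CMLw$. By (ii), $N\le CM\Gamma$. We can therefore fix $C'$ so that $4^{-M}\le N^{-4/\delta}/3$.

Suppose $q<1$ and (10) holds. A witness for $\mathcal C$ starts at a level in $[0,L]$. Since $h(z')\ge0$ and $L>\varepsilon w$, (13) forces $h(z)>(M+1)L$. So for each $i=1,\dots,M$ the witness contains a bridge in $U$ from level $iL$ to level $(i+1)L$.

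The parts before and after any one of these bridges each have excess at least $-7\delta w$. So each of the $M$ bridges has excess at most $15\delta w\le w$. The corresponding crossing events use disjoint levels, and each has probability at most $P_w(L)<1/4$. Lemma 11 gives
$$N^{-4/\delta}\le N^2q+4^{-M}+e^{-cw}.$$
Again $q\ge N^{-C}$. Hence $\tau(Kw)/L\le(2\Gamma)^C$, which proves (14).

### The contradiction

Let $\alpha_j=\log\tau(b^j)$ and $\beta_j=\log\Sigma(b^j)$. For large $j$ both sequences are finite, positive and nondecreasing. By (3) and the bound $\#Q_w\le(2\tau(w)+1)^d$, we have $j\le C\alpha_j$ and $\beta_j\le C\alpha_j$.

Fix an integer $k\ge1$ and apply (14) with $K=b^{k+1}$ and $w=b^j$. For all $j\ge j_0(k)$,
$$\alpha_{j+k+1}-\alpha_{j+1}\le C_*(1+\beta_{j+1}-\beta_{j-1}).$$
Sum over $j_0(k)\le j\le J$. Both sides telescope, and we get
$$k\,\alpha_{J+1}\le C_*(J+2\beta_{J+1})+O_k(1)\le C\alpha_{J+1}+O_k(1).$$
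Letting $J\to\infty$ gives $k\le C$. But $k$ was arbitrary, and $C$ does not depend on it. This contradiction shows that $\mu$ is differentiable at every $\xi\ne0$. ∎

## References

[A] K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, *Ann. Probab.* 25 (1997).

[AD] A. Auffinger, M. Damron, Differentiability at the edge of the percolation cone and related results in first-passage percolation, *Probab. Theory Related Fields* 156 (2013).

[ADH] A. Auffinger, M. Damron, J. Hanson, *50 Years of First-Passage Percolation*, AMS, 2017.

[DEP] B. Dembin, D. Elboim, R. Peled, Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation, arXiv:2204.02332.

[DK] M. Damron, N. Kubota, Rate of convergence in first-passage percolation under low moments, *Stochastic Process. Appl.* 126 (2016); arXiv:1406.3105.

[DR] A. Dunlap, L. Ryzhik, Viscous shock solutions to the stochastic Burgers equation, arXiv preprint, 2020.

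[JRS] C. Janjigian, F. Rassoul-Agha, T. Seppäläinen, Differentiability of the shape function in the planar corner growth model, arXiv:2611.33433.

[K] H. Kesten, Aspects of first passage percolation, *Lecture Notes in Math.* 1180, Springer, 1986.

[M] C. McDiarmid, General percolation and random graphs, *Adv. Appl. Probab.* 13 (1981).

[O] OpenAI, Strict convexity and differentiability of the planar exponential first-passage limit shape, preprint, September 2026, github.com/openai/math.

[T] M. Talagrand, Transportation cost for Gaussian and other product measures, *Geom. Funct. Anal.* 6 (1996).

[TV] T. Tao, V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.
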